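\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Dyes}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dno}{\mathcal{D}_{\mathrm{no}}}
\newcommand{\Tal}{\mathsf{Talagrand}}
\newcommand{\Bad}{\mathsf{Bad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\alt}{\operatorname{alt}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Testing $k$-Monotone Functions:\\ The Non-adaptive Query Complexity}
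\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A function $f:\zo^n\to\zo$ is \emph{$k$-monotone} if no increasing sequence of $k+1$ inputs has values $1,0,1,0,\dots$. The case $k=1$ is monotonicity, which is testable with $\tilde O(\sqrt n/\eps^2)$ queries. For each fixed $k\ge2$ and small constant $\eps$, testers that are both non-adaptive and one-sided are known to need $2^{\tilde\Theta(\sqrt n)}$ queries. Once either restriction is dropped, the published bounds leave a gap between $\mathrm{poly}(n)$ and $2^{\tilde O(\sqrt n)}$.

For every fixed $k\ge2$ we prove the following.
\begin{itemize}
\item For all $\eps$ between $1/\sqrt n$ and a small constant, the non-adaptive query complexity of $\eps$-testing $k$-monotonicity with two-sided error is $2^{\tilde\Theta(n^{1/4}/\sqrt\eps)}$.
\item An adaptive tester attains the same upper bound with one-sided error.
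\end{itemize}
The lower bound, which holds for all $k$ up to $\Omega(\sqrt n)$, adapts the construction that Chen, De, Li, Nadimpalli and Servedio gave for intersecting families. The testers locally evaluate an approximate solution of a convex program.
\end{abstract}

\section{Introduction}

The monotonicity of a Boolean function can be tested with $\tilde O(\sqrt n/\eps^2)$ non-adaptive queries \cite{KMS18}, and for non-adaptive testers this dependence on $n$ is essentially optimal \cite{CWX17}. Canonne, Grigorescu, Guo, Kumar and Wimmer \cite{CGGKW17} began the study of what happens when the function may change direction a few times. Call a sequence $x_1<x_2<\dots<x_j$ in $\zo^n$ an \emph{alternating chain of length $j$} for $f$ if $f(x_1)=1$ and $f(x_i)\ne f(x_{i+1})$ for all $i<j$. The function $f$ is \emph{$k$-monotone} if it has no alternating chain of length $k+1$.

Small values of $k$ already give classical properties. The $2$-monotone functions are the indicators of \emph{order-convex} set systems, which contain every set lying between two of their members. By a theorem of Markov \cite{Mar58}, a function has a circuit with at most $j$ negation gates exactly when it is $(2^{j+1}-1)$-monotone.

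For fixed $k\ge2$ and small constant $\eps$, the literature gives the following picture.
\begin{itemize}
\item There is a non-adaptive one-sided tester\footnote{A non-adaptive tester fixes all of its queries before it sees any answer. A one-sided tester never rejects a function that has the property.} with $2^{O(\sqrt n\log n\log(1/\eps))}$ queries \cite{CGGKW17}. Grigorescu, Kumar and Wimmer \cite{GKW19} proved that testers of this type need $2^{\Omega(\sqrt n)}$ queries.
\item Testers that only see uniformly random examples need $2^{\Omega(\sqrt n)}$ of them, even with two-sided error \cite{Bla24}.
\item For two-sided testers that choose their queries, the only published lower bounds we know of are polynomial in $n$ and come from monotonicity \cite{CGGKW17}. We know of no published tester, of any type, that makes $2^{o(\sqrt n)}$ queries.
\end{itemize}

\noindent{\bf This Work.} These results leave open whether the exponential cost belongs to the property or to the restrictions placed on the tester. We settle this question for non-adaptive testers. With two-sided error the cost remains exponential, but the correct exponent is $n^{1/4}$.

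\subsection{Main Results}

Throughout, $c>0$ is a small enough absolute constant, and tildes hide factors polylogarithmic in $n/\eps$.

\medskip
\noindent{\bf Positive Results: Algorithms for Testing $k$-Monotonicity.} Dropping either of the two restrictions in \cite{GKW19} is enough to get below their bound.

\begin{theorem}[Testers for $k$-monotonicity]\label{thm:ub}
Let $2\le k\le n$ and $0<\eps<1$. Then $k$-monotonicity of $f:\zo^n\to\zo$ can be $\eps$-tested with $n^{O(R)}$ queries, where
\[
R=O\!\left(k\cdot\min\{k,1/\eps\}\cdot\frac{n^{1/4}}{\sqrt\eps}\cdot\log\frac n\eps\right),
\]
by (a) a non-adaptive tester with two-sided error, and by (b) an adaptive tester with one-sided error.
\end{theorem}

\noindent{\bf Negative Results: Lower Bounds for Testing $k$-Monotonicity.} The exponent in part (a) has the right dependence on both $n$ and $\eps$.

\begin{theorem}[Two-sided lower bound for $k$-monotonicity]\label{thm:lb}
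Let $2\le k\le c\sqrt n$ and $1/\sqrt n\le\eps\le c$. Every non-adaptive $\eps$-tester for $k$-monotonicity of $f:\zo^n\to\zo$, even with two-sided error, makes $2^{\Omega(n^{1/4}/\sqrt\eps)}$ queries.
\end{theorem}

When $\eps<1/\sqrt n$, the bound $2^{\Omega(\sqrt n)}$ for $\eps=1/\sqrt n$ still applies, and the tester of \cite{CGGKW17} matches it. This gives the following characterization.

\begin{corollary}\label{cor:tight}
For $2\le k\le\mathrm{polylog}(n)$ and $1/\mathrm{poly}(n)\le\eps\le c$, the non-adaptive query complexity of $\eps$-testing $k$-monotonicity is
\[
2^{\tilde\Theta(\min\{n^{1/4}/\sqrt\eps,\ \sqrt n\})}.
\]
\end{corollary}

For example, at small constant $\eps$, allowing a circuit a single negation gate ($k=3$) raises the non-adaptive complexity of testing from $\tilde\Theta(\sqrt n)$ to $2^{\tilde\Theta(n^{1/4})}$. We prove no lower bound against adaptive testers; see Section~\ref{sec:discussion}.

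\subsection{Techniques}

\noindent{\bf Lower Bounds.} Theorem~\ref{thm:lb} rests on the idea behind the intersectingness lower bound of Chen, De, Li, Nadimpalli and Servedio \cite{CDLNS23b}. They hide a few \emph{action} variables among many \emph{control} variables. A random DNF on the control variables carves out mutually incomparable cells, one for each term. Every cell has a low part and a high part, according to the weight of the action variables, and the function vanishes everywhere else. The two hard distributions differ only in how the low and high parts of a cell are correlated. Two queries that are far enough apart to reach both parts are unlikely to stay in one cell.

We switch on exactly one part of each cell in the yes case, and both parts or neither in the no case. A part that is switched on is filled with about $k$ alternations. The low and high parts use separate blocks of variables for this purpose, so that in the no case a chain can collect the alternations of both.

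\medskip
\noindent{\bf Algorithms.} A function $f$ is $k$-monotone exactly when some real \emph{potential} $p$, with $f\le p\le k$, never decreases along an edge of the cube and increases by at least $1$ on every edge where $f$ changes. We measure the failure of these linear constraints by a convex energy. A directed Poincar\'e inequality shows that if $f$ is $\eps$-far from $k$-monotone, then every potential has energy $\Omega_k(\eps)$.

If $f$ is $k$-monotone, there is a potential of energy zero. It is monotone and bounded, so the squared norm of its gradient is $O_k(\sqrt n)$. Accelerated gradient descent in the corresponding norm therefore separates the two cases after $\tilde O_k(n^{1/4}/\sqrt\eps)$ steps. A step in this norm involves a Laplacian system, which we replace by an average over $O(n^3)$ fixed shifts. Each step then multiplies the number of values of $f$ needed to evaluate the potential at a point by only $\mathrm{poly}(n)$.

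The non-adaptive tester estimates the final energy by sampling. The adaptive tester treats the remaining constraint violations as a flow and follows it upward to an alternating chain.

\subsection{Related Work}

The random DNF is due to Talagrand \cite{Tal96}, and hidden action variables to Pallavoor, Raskhodnikova and Waingarten \cite{PRW22}. The two were combined in \cite{CDLNS23a} to prove a lower bound for tolerant monotonicity testing. The step we take from \cite{CDLNS23b} is to make the function vanish off the cells, so that the yes-functions have a different property exactly.

The description of $k$-monotone functions by levels (Fact~\ref{fact:levels}) is standard; see \cite{BCOST15,CGGKW17}. The Poincar\'e inequality we use is due to Fei and Ferreira Pinto Jr.\ \cite{FF25}, following \cite{Fer24}. Simulating a local iteration at random points goes back to Parnas and Ron \cite{PR07}, and local algorithms were applied to monotonicity, at cost $2^{\tilde O(\sqrt n)}$, in \cite{LRV22,LV23}. Lee, Rao and Srivastava \cite{LRS13} combined acceleration with Laplacian systems to compute flows and cuts. Our choice of shifts is a sampling argument in the style of Alon and Roichman \cite{AR94}.

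\section{Preliminaries}

Distances and densities refer to the uniform distribution. A function is \emph{$\eps$-far} from $k$-monotone if it differs from every $k$-monotone function on at least an $\eps$ fraction of the inputs. An \emph{$\eps$-tester} accepts $k$-monotone functions and rejects $\eps$-far functions, each with probability at least $2/3$. We write $|x|$ for Hamming weight, $y_+=\max\{y,0\}$ and $y_-=\max\{-y,0\}$.

\begin{fact}\label{fact:levels}
(i) If $\ell:\zo^n\to\{0,\dots,k\}$ is monotone, then $\ell\bmod2$ is $k$-monotone.

(ii) Given $f$ and $X\subseteq\zo^n$, let $\ell_X(x)$ be the greatest length of an alternating chain for $f$ inside $\{y\in X:y\le x\}$, or $0$ if there is none. Then $\ell_X$ is monotone, and $\ell_X(x)\equiv f(x)\pmod2$ for all $x\in X$.
\end{fact}

\begin{proof}
For (i), $\ell$ is at least $1$ at the start of an alternating chain and strictly increases along it. For (ii), monotonicity is clear. If the congruence failed at $x\in X$, then $x$ could be appended to a longest chain.
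\end{proof}

\subsection{Lower Bounds for Testing Algorithms}

We use Yao's principle in the following form.

\begin{lemma}\label{lem:yao}
Let $\delta>0$ be a constant. Suppose that $\Dyes$ is supported on $k$-monotone functions and that a draw from $\Dno$ is $\eps$-far from $k$-monotone with probability at least $\delta$. Suppose also that, for every $q$, the values at any $q$ fixed points have distributions under $\Dyes$ and $\Dno$ within total variation distance $q^2\eta$. Then non-adaptive $\eps$-testers need $\Omega(\eta^{-1/2})$ queries.
\end{lemma}

\begin{proof}
Repeat the tester $O(1)$ times to reduce its error to $\delta/4$. Its rejection probabilities under the two distributions then differ by at least $\delta(1-\delta/4)-\delta/4\ge\delta/2$. Some fixing of its coins preserves this difference, so $q^2\eta\ge\delta/2$.
\end{proof}

\subsection{Talagrand's Random DNF}

\begin{definition}
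A draw $T\sim\Tal(d,w)$ is a list of $2^w$ independent terms on $d$ variables. Each term is the conjunction of $w$ variables chosen uniformly with replacement. For $x\in\zo^d$, let $S_T(x)$ be the set of indices of the terms that $x$ satisfies.
\end{definition}

The next proposition is a variant of the unique-term estimate in \cite{CDLNS23a,CDLNS23b}. Put $c_0=e^{-15}$.

\begin{proposition}\label{prop:unique}
Let $4\le w\le d$ and $X=\{x\in\zo^d:d/2\le|x|\le d/2+d/w\}$. Then $X$ has density $\Omega(\min\{1,\sqrt d/w\})$, and $\Pr_T[|S_T(x)|=1]\ge c_0$ for every $x\in X$.
\end{proposition}

\begin{proof}
The set $X$ contains at least $\lfloor d/w\rfloor\ge d/(2w)$ consecutive levels, starting at $\lceil d/2\rceil$. Every level within $\sqrt d$ of $d/2$ has density $\Omega(1/\sqrt d)$, which gives the first claim. A point $x\in X$ satisfies a given term with probability $\pi=(|x|/d)^w$, and $2^{-w}\le\pi\le e^22^{-w}\le1/2$. It therefore satisfies exactly one term with probability $2^w\pi(1-\pi)^{2^w-1}\ge e^{-2e^2}\ge c_0$.
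\end{proof}

\subsection{Analytic Tools}

An \emph{edge} is a pair $(x,y)$ with $x<y$ and $|y|=|x|+1$. For real functions on the vertices, and also for real functions on the edges, we put
\[
\ip gh=2^{-n}\sum gh,\qquad\|h\|^2=\ip hh,\qquad\|h\|_1=2^{-n}\sum|h|,
\]
where the sums run over the whole domain. For a vertex function $h$, let $\nabla h(x,y)=h(y)-h(x)$. For an edge function $J$, let $\dv J(x)$ be the sum of $J$ over the edges leaving $x$ minus its sum over the edges entering $x$. Then $\ip{\nabla h}J=-\ip h{\dv J}$. Since $|x|$ edges enter $x$ and $n-|x|$ edges leave it, Cauchy--Schwarz gives
\begin{equation}\label{eq:drift}
2^{-n}\sum_e\nabla h(e)=\E_x\big[h(x)(2|x|-n)\big]\le\sqrt n\,\|h\|.
\end{equation}
We also define
\[
Hh=h-\dv\nabla h,\qquad\|h\|_H^2=\ip h{Hh}=\|h\|^2+\|\nabla h\|^2.
\]
Explicitly, $Hh(x)=h(x)+\sum_i(h(x)-h(x\oplus e_i))$. So the character $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$ is an eigenfunction of $H$ with eigenvalue $1+2|S|\le3n$.

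We rely on two published results.

\begin{theorem}[Directed Poincar\'e inequality \cite{FF25}]\label{thm:poincare}
For every $h:\zo^n\to\R$ there is a monotone $g:\zo^n\to\R$ with $\|h-g\|^2\le\frac12\|(\nabla h)_-\|^2$.
\end{theorem}

(The constant appears as $1/4$ in \cite{FF25}, where each edge is counted at both endpoints.)

\begin{theorem}[Accelerated gradient descent {\cite{Nes04}, \cite[Theorem 3.18]{Bub15}}]\label{thm:agd}
Let $G$ be $\mu$-strongly convex and $L$-smooth on a Euclidean space with norm $\|\cdot\|_*$, and let $p^*$ be its minimizer. Put $\kappa=L/\mu$ and $\theta=(\sqrt\kappa-1)/(\sqrt\kappa+1)$. Starting from $p_0=q_0=0$, let
\[
p_{i+1}=q_i-\tfrac1L\operatorname{grad}G(q_i),\qquad q_{i+1}=p_{i+1}+\theta(p_{i+1}-p_i).
\]
Then $G(p_i)-G(p^*)\le\frac{L+\mu}2\|p^*\|_*^2\,e^{-i/\sqrt\kappa}$ for all $i$.
\end{theorem}

\section{Lower Bounds for Testing $k$-Monotonicity}\label{sec:lb}

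This section proves Theorem~\ref{thm:lb}. We may assume that $n$ is large.

\subsection{The $\Dyes$ and $\Dno$ Distributions}

Let $r=\lfloor k/2\rfloor$, $m=4r^2$ and $N=n-2m\ge n/2$. We write inputs as $(x,u,v)\in\zo^N\times\zo^m\times\zo^m$. The alternations come from the function
\[
\varphi(u)=\mathbf 1\big\{|u|-m/2\in\{0,2,\dots,2r-2\}\big\}.
\]
It equals $1$ on exactly $r$ levels, so it is $2r$-monotone.

For a constant $0<c_1\le1/4$, to be fixed in Lemma~\ref{lem:no}, let
\[
t=\lfloor c_1n^{1/4}/\sqrt\eps\rfloor,\qquad a=t^2,\qquad w=7a,\qquad d=N-a.
\]
Since $\eps\ge1/\sqrt n$ we have $8a\le N$, and hence $w\le d$ and $d\ge n/3$. A string in $\zo^a$ is \emph{low} if its weight is at most $a/2$, and \emph{high} if its weight is at least $a/2+t$. Both kinds of strings have density $\Omega(1)$.

\begin{definition}
A function $f$ is drawn from $\Dyes$ or $\Dno$ as follows.
\begin{enumerate}
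\item Choose a uniformly random set $A\subseteq[N]$ of $a$ action variables. The control variables are $C=[N]\setminus A$.
\item Draw $T\sim\Tal(d,w)$ on the variables in $C$.
\item For each term $j$, draw an independent uniform bit $\alpha_j$. Set $\beta_j=1-\alpha_j$ in $\Dyes$, and $\beta_j=\alpha_j$ in $\Dno$.
\item Output
\[
f(x,u,v)=\begin{cases}
\alpha_j\,\varphi(u)&\text{if $S_T(x_C)=\{j\}$ and $x_A$ is low},\\
\beta_j\,\varphi(v)&\text{if $S_T(x_C)=\{j\}$ and $x_A$ is high},\\
0&\text{otherwise}.
\end{cases}
\]
\end{enumerate}
\end{definition}

\subsection{Distance to $k$-Monotonicity}

\begin{lemma}\label{lem:yes}
Every function in the support of $\Dyes$ is $2r$-monotone, and hence $k$-monotone.
\end{lemma}

\begin{proof}
Suppose there is an alternating chain of length $2r+1$. Its two endpoints have value $1$, so each satisfies a unique term. The set $S_T$ only grows along a chain, so every point of the chain satisfies the same unique term $j$.

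If $\alpha_j=1$, then $\beta_j=0$. Both endpoints are then low, and so is every point between them. Thus $f=\varphi(u)$ on the whole chain, which contradicts the $2r$-monotonicity of $\varphi$. If $\alpha_j=0$, then the whole chain is high and $f=\varphi(v)$ on it, which gives the same contradiction.
\end{proof}

\begin{lemma}\label{lem:no}
If $c_1$ and $c$ are small enough, then $f\sim\Dno$ is $\eps$-far from $k$-monotone with probability at least $c_0/4$.
\end{lemma}

\begin{proof}
Call $x_C$ \emph{live} if $S_T(x_C)=\{j\}$ for some $j$ with $\alpha_j=\beta_j=1$. Let $X$ be the set from Proposition~\ref{prop:unique}. The live fraction of $X$ lies in $[0,1]$ and has mean at least $c_0/2$. So it is at least $c_0/4$ with probability at least $c_0/4$. In that event the live strings have density $\Omega(\min\{1,\sqrt n/w\})$.

Fix a live $x_C$ and a $k$-monotone $g$. Let $\delta$ be the fraction of the triples $(x_A,u,v)$ on which $f$ and $g$ differ. We show that $\delta=\Omega(1)$.

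Draw independent uniformly random maximal chains in the three cubes of $x_A$, $u$ and $v$. Let $u_i$ and $v_i$ be the points of weight $m/2+i$ on the last two chains. By choosing levels at random with the appropriate probabilities, we also pick
\begin{itemize}
\item on the first chain, a uniform low string $y^-$ and a uniform high string $y^+$;
\item on the second chain, a uniform string $u^+$ of weight at least $m/2+2r$;
\item on the third chain, a uniform string $v^-$ of weight at most $m/2$.
\end{itemize}
Then
\[
(y^-,u_0,v^-)<\dots<(y^-,u_{2r-1},v^-)<(y^+,u^+,v_0)<\dots<(y^+,u^+,v_{2r-1})
\]
is an alternating chain of length $4r$ for $f$.

Prepend a $0$ to the list of values along this chain. The list changes value $4r$ times for $f$, and at most $k\le2r+1$ times for $g$. Altering one entry removes at most two changes, so $f$ and $g$ differ on at least $r$ points of the chain.

On the other hand, the $4r$ points are uniformly distributed on $4r$ disjoint sets of triples. Each of these sets has density $\Omega(1/r)$, because $\sqrt m=2r$. The expected number of points of the chain where $f\ne g$ is therefore $O(r\delta)$. Hence $\delta=\Omega(1)$.

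In the event above, then, $f$ has distance at least $c_2\min\{1,\sqrt n/w\}$ from every $k$-monotone function, for an absolute constant $c_2>0$. Since $\sqrt n/w\ge\eps/(7c_1^2)$, it suffices to take $7c_1^2\le c_2$ and $c\le c_2$.
\end{proof}

\subsection{Indistinguishability of $\Dyes$ and $\Dno$}

Fix $q$ query points. For $x,y\in\zo^N$, let $\Bad_{xy}$ be the event that $x_A$ is low, $y_A$ is high, and $S_T(x_C)=S_T(y_C)=\{j\}$ for some $j$. Let $\Bad$ be the event that $\Bad_{xy}$ holds for the first components $x,y$ of some two queries. It depends only on $(A,T)$, which has the same distribution under $\Dyes$ and $\Dno$.

\begin{lemma}\label{lem:views}
Conditioned on any $(A,T)$ outside $\Bad$, the answers to the queries have the same distribution under $\Dyes$ and $\Dno$.
\end{lemma}

\begin{proof}
For each $j$, the answers depend on at most one of the bits $\alpha_j,\beta_j$, and $(A,T)$ determines which one. Under both distributions these bits are uniform, and independent for different $j$.
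\end{proof}

\begin{lemma}\label{lem:bad}
For all $x,y\in\zo^N$ we have $\Pr[\Bad_{xy}]\le e^{-t}$.
\end{lemma}

\begin{proof}
Let $D=\{i:x_i=0,\ y_i=1\}$ and $Y=|D\cap A|$. The event $\Bad_{xy}$ requires $Y\ge t$.

Condition on $A$ and on $S_T(y_C)=\{j\}$. The $w$ variables of term $j$ are then independent and uniform among the ones of $y_C$. For $x_C$ to satisfy this term they must all avoid $D\setminus A$, which has probability at most $e^{-w(|D|-Y)/N}$. Since $w\le N$,
\[
\Pr[\Bad_{xy}]\le e^{-w|D|/N}\,\E\big[\mathbf 1\{Y\ge t\}\,e^{Y}\big]\le e^{-w|D|/N}\,e^{-t}\,\E[e^{2Y}].
\]
Exponential moments of a sum sampled without replacement are at most those of the sum sampled with replacement \cite[Theorem 4]{Hoe63}. Therefore
\[
\E[e^{2Y}]\le\big(1+(e^2-1)|D|/N\big)^a\le e^{7a|D|/N}=e^{w|D|/N}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
By Lemmas~\ref{lem:views} and~\ref{lem:bad} and a union bound, the two distributions of answers are within total variation distance $q^2e^{-t}$. Lemmas~\ref{lem:yes} and~\ref{lem:no} supply the other hypotheses of Lemma~\ref{lem:yao}. So a tester needs $\Omega(e^{t/2})=2^{\Omega(n^{1/4}/\sqrt\eps)}$ queries.
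\end{proof}

\section{Upper Bounds}\label{sec:ub}

Both testers use the same potential, which we construct in Sections~\ref{sec:energy} and~\ref{sec:local}. The parameters are
\[
\tau=\max\Big\{\frac1{4k},\frac\eps{16}\Big\},\qquad
\gamma=\frac{\eps\tau^2}2,\qquad
\lambda=\frac\gamma{100k^2\sqrt n},\qquad
R=\Big\lceil\sqrt{8/\lambda}\,\ln\frac{192n^2}{\lambda^3}\Big\rceil.
\]
This $R$ has the order stated in Theorem~\ref{thm:ub}. Note that $\tau\le1/8$, and that $k$ and $1/\gamma$ are at most $R^2$.

\subsection{The Energy of a Potential}\label{sec:energy}

Let $b=|\nabla f|$ be the indicator of the edges on which $f$ changes.

\begin{definition}
For a \emph{potential} $p:\zo^n\to\R$, let
\[
J_p=(b-\nabla p)_+,\qquad s_p=(f-p)_+-(p-k)_+,\qquad\En(p)=\|J_p\|^2+\|s_p\|^2.
\]
We call $\En(p)$ the \emph{energy} of $p$.
\end{definition}

Thus $|s_p(x)|$ is the distance from $p(x)$ to the interval $[f(x),k]$.

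\begin{lemma}\label{lem:complete}
If $f$ is $k$-monotone, then some potential $\ell$ has $\En(\ell)=0$ and $\|\ell\|_H^2\le2k^2\sqrt n$.
\end{lemma}

\begin{proof}
Take $\ell=\ell_X$ from Fact~\ref{fact:levels} with $X=\zo^n$. It is monotone, takes values in $\{0,\dots,k\}$, and has the parity of $f$. Hence $f\le\ell\le k$ and $\nabla\ell\ge b$, so $\En(\ell)=0$. Since $0\le\nabla\ell\le k$, inequality \eqref{eq:drift} gives $\|\nabla\ell\|^2\le k\sqrt n\,\|\ell\|\le k^2\sqrt n$. Finally, $\|\ell\|^2\le k^2$.
\end{proof}

\begin{lemma}\label{lem:sound}
If $f$ is $\eps$-far from $k$-monotone, then $\En(p)\ge\gamma$ for every potential $p$.
\end{lemma}

\begin{proof}
Suppose $\En(p)<\gamma$. We have $\nabla(p\pm f)\ge\nabla p-b\ge-J_p$. By Theorem~\ref{thm:poincare} there are monotone functions $g^+$ and $g^-$ with
\[
\|p+f-g^+\|^2+\|p-f-g^-\|^2\le\|J_p\|^2.
\]
Let $X$ be the set of points at which $|p+f-g^+|$, $|p-f-g^-|$ and $|s_p|$ are all at most $\tau$. By Markov's inequality, the complement of $X$ has density at most $\En(p)/\tau^2<\eps/2$.

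Let $x<y$ be points of $X$ with $f(x)\ne f(y)$. Then $p(y)\ge p(x)+1-2\tau$. This follows from $g^+(y)\ge g^+(x)$ when $f(x)=1$, and from $g^-(y)\ge g^-(x)$ when $f(x)=0$. Along an alternating chain of length $j$ in $X$, the potential starts at $1-\tau$ or more and ends at $k+\tau$ or less. So $1-\tau+(j-1)(1-2\tau)\le k+\tau$, which says that
\[
j\le K:=\lfloor k/(1-2\tau)\rfloor.
\]
Thus $\ell_X$ takes values in $\{0,\dots,K\}$, and $\ell_X\bmod2$ agrees with $f$ on $X$. If $K=k$, then Fact~\ref{fact:levels} shows that $f$ is within $\eps/2$ of a $k$-monotone function, a contradiction.

Suppose $K>k$. Then $\tau=\eps/16$, because $\tau=1/(4k)$ would give $k/(1-2\tau)<k+1$. Let $h$ be the even number in $\{K-k,K-k+1\}$, so that $h\le2(K-k)\le4\tau K\le K$. The range $\{1,\dots,K\}$ contains $\lfloor K/h\rfloor\ge K/(2h)$ disjoint intervals of $h$ integers. For one of them, say $I=\{i+1,\dots,i+h\}$, the set $\ell_X^{-1}(I)$ has density at most $2h/K\le\eps/2$. Define
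\[
\ell'=\min\{\ell_X,i\}+(\ell_X-i-h)_+.
\]
This function is monotone, is at most $K-h\le k$, and has the parity of $\ell_X$ outside $\ell_X^{-1}(I)$. So $\ell'\bmod2$ is $k$-monotone and has distance less than $\eps$ from $f$, again a contradiction.
\end{proof}

\subsection{Computing a Potential Locally}\label{sec:local}

We first approximate $H^{-1}$ by an operator that reads few values.

\begin{lemma}\label{lem:shifts}
There is a multiset $Z\subseteq\zo^n$ of size $O(n^3)$ such that the operator
\[
Mh(x)=\frac1{|Z|}\sum_{z\in Z}h(x\oplus z)
\]
satisfies $\frac12H^{-1}\preceq M\preceq2H^{-1}$.
\end{lemma}

\begin{proof}
Choose $j\ge0$ with probability $\frac1{n+1}(\frac n{n+1})^j$, and let $z$ be the XOR of $j$ independent uniformly random unit vectors. Then
\[
\E[\chi_S(z)]=\frac1{n+1}\sum_{j\ge0}\Big(\frac{n-2|S|}{n+1}\Big)^j=\frac1{1+2|S|}\ge\frac1{3n}.
\]
This is the eigenvalue of $H^{-1}$ on $\chi_S$. Let $Z$ consist of $O(n^3)$ independent copies of $z$. By Hoeffding's inequality and a union bound, with positive probability the average of $\chi_S$ over $Z$ is within $1/(6n)$ of its expectation for all $2^n$ sets $S$. This average is the eigenvalue of $M$ on $\chi_S$.
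\end{proof}

We will approximately minimize $G(p)=\frac12\En(p)+\frac\lambda2\|p\|_H^2$. Its gradient with respect to $\ip\cdot\cdot$ is
\begin{equation}\label{eq:rho}
\rho_p=\dv J_p-s_p+\lambda Hp.
\end{equation}
On the real line, half the squared distance to an interval is convex and has a $1$-Lipschitz derivative. Applying this at every vertex and every edge, and using $\lambda\le1$, gives
\begin{equation}\label{eq:breg}
\tfrac\lambda2\|h\|_H^2\le G(p+h)-G(p)-\ip{\rho_p}h\le\|h\|_H^2\qquad\text{for all }p,h.
\end{equation}

\begin{proposition}\label{prop:local}
There is a set $D\subseteq\zo^n$ of size $n^{O(R)}$, independent of $f$, and a deterministic rule that assigns a potential $p$ to each $f$, such that:
\begin{enumerate}
\item[(i)] $p(x)$ can be computed from the values of $f$ on $x\oplus D$;
\item[(ii)] $|p(x)|\le B:=k(7n)^R$ for all $x$;
\item[(iii)] $\|\rho_p\|\le\lambda$;
\item[(iv)] if $f$ is $k$-monotone, then $\En(p)\le\gamma/4$.
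\end{enumerate}
\end{proposition}

\begin{proof}
Equip the vertex functions with the inner product $\ip g{M^{-1}h}$ and its norm $\|\cdot\|_*$. In this space the gradient of $G$ at $p$ is $M\rho_p$. Lemma~\ref{lem:shifts} gives $\frac12\|h\|_*^2\le\|h\|_H^2\le2\|h\|_*^2$. So by \eqref{eq:breg}, $G$ is $(\lambda/2)$-strongly convex and $4$-smooth. Run the iteration of Theorem~\ref{thm:agd} with $\kappa=8/\lambda$, namely
\[
p_{i+1}=q_i-\tfrac14M\rho_{q_i},\qquad q_{i+1}=p_{i+1}+\theta(p_{i+1}-p_i),
\]
and let $p=p_R$.

\emph{Item (i).} The value $\rho_q(x)$ depends only on $q$ and $f$ at $x$ and its $n$ neighbors. Put $D_0=\{0\}$ and
\[
D_{i+1}=D_i\cup\big(D_i\oplus Z\oplus\{0,e_1,\dots,e_n\}\big).
\]
By induction, $p_i(x)$ and $q_i(x)$ are determined by $f$ on $x\oplus D_i$. The set $D=D_R$ has size at most $(1+(n+1)|Z|)^R=n^{O(R)}$.

\emph{Item (ii).} Suppose $|p_i|,|q_i|\le B_i$ everywhere, with $B_i\ge k$. Then $J_{q_i}\le3B_i$, $|s_{q_i}|\le2B_i$ and $|Hq_i|\le(2n+1)B_i$, so $|\rho_{q_i}|\le8nB_i$. Since $M$ is an average, $|p_{i+1}|\le3nB_i$ and $|q_{i+1}|\le7nB_i$.

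\emph{Item (iii).} Let $p^*$ minimize $G$. Then $\frac\lambda4\|p^*\|_*^2\le G(p^*)\le G(0)\le n$. By Theorem~\ref{thm:agd} and the choice of $R$,
\begin{equation}\label{eq:gap}
G(p)-G(p^*)\le\frac{16n}\lambda\,e^{-R/\sqrt\kappa}\le\frac{\lambda^2}{12n}.
\end{equation}
Now take $h=-\rho_p/(6n)$ in \eqref{eq:breg} and use $\|h\|_H^2\le3n\|h\|^2$. This gives $G(p^*)\le G(p)-\|\rho_p\|^2/(12n)$. Together with \eqref{eq:gap}, it follows that $\|\rho_p\|\le\lambda$.

\emph{Item (iv).} With $\ell$ from Lemma~\ref{lem:complete}, inequality \eqref{eq:gap} gives
\[
\En(p)\le2G(p)\le2G(\ell)+\lambda\le3\lambda k^2\sqrt n\le\gamma/4.\qedhere
\]
\end{proof}

For the rest of the section, $p$ is this potential, $J=J_p$, $s=s_p$ and $\rho=\rho_p$. By item (i), $s(x)$ and the values of $J$ on the edges leaving $x$ can be computed from $n^{O(R)}$ queries whose locations depend only on $x$. By item (ii), $0\le J\le3B$ and $|s|\le2B$.

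\subsection{A Non-adaptive Tester with Two-Sided Error}

Let $\mathsf e(x)=s(x)^2+\sum_yJ(x,y)^2$, where the sum is over the edges leaving $x$. Then $\E_x[\mathsf e(x)]=\En(p)$ and $0\le\mathsf e(x)\le13nB^2$.

\begin{quote}
\textsf{Energy-Tester}$(f)$:
\begin{enumerate}
\item Draw $\lceil16(13nB^2/\gamma)^2\rceil$ independent uniform points $x$.
\item Compute $\mathsf e(x)$ for each of them.
\item Accept if the average of these values is at most $\gamma/2$. Otherwise reject.
\end{enumerate}
\end{quote}

\begin{proof}[Proof of Theorem~\ref{thm:ub}(a)]
The tester is non-adaptive and makes $n^{O(R)}$ queries. By Hoeffding's inequality, its average is within $\gamma/4$ of $\En(p)$ with probability at least $1-2e^{-2}>2/3$. If $f$ is $k$-monotone, then $\En(p)\le\gamma/4$ by Proposition~\ref{prop:local}. If $f$ is $\eps$-far, then $\En(p)\ge\gamma$ by Lemma~\ref{lem:sound}.
\end{proof}

\subsection{An Adaptive Tester with One-Sided Error}

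We now regard $J$ as a flow, with net outflow $\sigma=\dv J$ at each vertex. The next lemma says that when $f$ is far, the paths of this flow carry more than $k$ alternations on average.

\begin{lemma}\label{lem:flow}
If $f$ is $\eps$-far from $k$-monotone, then $\ip{\sigma_+}f+\ip Jb-k\|\sigma_-\|_1\ge\gamma/2$.
\end{lemma}

\begin{proof}
Write $\En=\En(p)$, which is at least $\gamma$ by Lemma~\ref{lem:sound}. By \eqref{eq:rho}, $\sigma=s+\xi$ with $\xi=\rho-\lambda Hp$. The definitions of $J$ and $s$ give the pointwise identities
\[
Jb=J^2+J\,\nabla p\qquad\text{and}\qquad-sp=s^2-s_+f+ks_-.
\]
Moreover $\ip J{\nabla p}=-\ip\sigma p=-\ip sp-\ip\rho p+\lambda\|p\|_H^2$. Hence
\[
\ip Jb\ge\En-\ip{s_+}f+k\|s_-\|_1-\ip\rho p.
\]
Since $|\sigma_+-s_+|\le|\xi|$ and $|\sigma_--s_-|\le|\xi|$, we obtain
\begin{equation}\label{eq:flow}
\ip{\sigma_+}f+\ip Jb-k\|\sigma_-\|_1\ge\En-(k+1)\|\xi\|_1-\ip\rho p.
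\end{equation}

It remains to bound the two error terms. From $|p|\le k+|s|$ we get $\|p\|\le k+\sqrt\En$. On every edge, $|\nabla p|\le\nabla p+2J$. There are $n2^{n-1}$ edges, so \eqref{eq:drift} and Cauchy--Schwarz give
\[
\|\nabla p\|_1\le\sqrt n\,\|p\|+\sqrt{2n}\,\|J\|\le\sqrt n\,(k+3\sqrt\En).
\]
Using $\|\rho\|\le\lambda$ and $k\ge2$, we deduce that
\[
\|\xi\|_1\le\|\rho\|+\lambda\|p\|+2\lambda\|\nabla p\|_1\le\lambda\sqrt n\,(4k+7\sqrt\En)\le4k\lambda\sqrt n\,(1+\sqrt\En).
\]
Also $\ip\rho p\le\lambda(k+\sqrt\En)$. As $k+1\le3k/2$, the error terms in \eqref{eq:flow} add up to at most
\[
7k^2\lambda\sqrt n\,(1+\sqrt\En)=0.07\,\gamma\,(1+\sqrt\En)\le0.14\,\En,
\]
where the last step uses $\gamma\le\En$ and $\gamma\le\sqrt\gamma\le\sqrt\En$. The right side of \eqref{eq:flow} is therefore at least $0.86\,\En\ge\gamma/2$.
\end{proof}

For an upward path $P$ starting at $x$, let $\alt(P)=f(x)+\sum_{e\in P}b(e)$. This counts the changes in the list of values of $f$ along $P$, after a $0$ is prepended. So $P$ contains an alternating chain of length $\alt(P)$.

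\begin{quote}
\textsf{Flow-Tester}$(f)$:
\begin{enumerate}
\item Repeat the following $\lceil12n^2B/\gamma\rceil$ times.
\begin{enumerate}
\item Start at a uniformly random point.
\item While $J$ is positive on some edge leaving the current point, move along such an edge, chosen with probability proportional to $J$.
\item Query $f$ along the resulting path $P$, and reject if $\alt(P)>k$.
\end{enumerate}
\item Accept.
\end{enumerate}
\end{quote}

\begin{proof}[Proof of Theorem~\ref{thm:ub}(b)]
Each path has at most $n$ edges, so the tester makes $n^{O(R)}$ queries. It rejects only after it has seen an alternating chain of length $k+1$, so it is one-sided.

Suppose $f$ is $\eps$-far. Since $\sigma$ sums to zero, we may put $W=\|\sigma_+\|_1=\|\sigma_-\|_1$. We have $W>0$: otherwise $J$ would be a nonnegative circulation on an acyclic graph, hence zero, contrary to Lemma~\ref{lem:flow}.

Consider an auxiliary random path $P'$. Let $F(x)$ be the flow entering $x$ plus $\sigma_+(x)$; this equals the flow leaving $x$ plus $\sigma_-(x)$. The path $P'$ starts at $x$ with probability $\sigma_+(x)/(2^nW)$. From a point $x$ it takes each outgoing edge $e$ with probability $J(e)/F(x)$, and it stops with probability $\sigma_-(x)/F(x)$. By induction on $|x|$, it visits $x$ with probability $F(x)/(2^nW)$, and so it uses the edge $e$ with probability $J(e)/(2^nW)$. By Lemma~\ref{lem:flow},
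\[
W\cdot\E[\alt(P')-k]=\ip{\sigma_+}f+\ip Jb-kW\ge\gamma/2.
\]
Since $\alt(P')-k\le n$, it follows that $W\cdot\Pr[\alt(P')>k]\ge\gamma/(2n)$.

Given a common starting point, $P'$ can be coupled to be a prefix of the tester's path $P$, and then $\alt(P)\ge\alt(P')$. Also $\sigma_+\le3nB$, so every starting point is at least $W/(3nB)$ times as likely for $P$ as for $P'$. One repetition therefore rejects with probability at least
\[
\frac W{3nB}\Pr[\alt(P')>k]\ge\frac\gamma{6n^2B}.
\]
The tester rejects with probability at least $1-e^{-2}>2/3$.
\end{proof}

\section{Discussion: How Much Does Adaptivity Help?}\label{sec:discussion}

Corollary~\ref{cor:tight} determines the non-adaptive complexity up to polylogarithmic factors in the exponent when $k$ is at most polylogarithmic. For larger $k$ our bounds separate, since the exponent in Theorem~\ref{thm:ub} grows with $k$ and the exponent in Theorem~\ref{thm:lb} does not.

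The larger gap concerns adaptive testers. Theorem~\ref{thm:ub}(b), together with \cite{GKW19}, shows that adaptivity helps one-sided testers by a factor exponential in $\sqrt n$. It may help much more. Lemma~\ref{lem:bad} needs the two query points to be independent of the DNF, whereas an adaptive tester can try to learn a term and then stay inside its cell. We do not know how to prevent this.

\begin{question}
For constant $\eps$, does $2$-monotonicity have an adaptive $\eps$-tester that makes $\mathrm{poly}(n)$ queries?
\end{question}

\begin{thebibliography}{CDLNS23b}
\small

\bibitem[AR94]{AR94} N.~Alon and Y.~Roichman. Random Cayley graphs and expanders. \emph{Random Structures \& Algorithms}, 1994.

\bibitem[BCOST15]{BCOST15} E.~Blais, C.~Canonne, I.~Oliveira, R.~Servedio, and L.-Y.~Tan. Learning circuits with few negations. In \emph{RANDOM}, 2015.

\bibitem[Bla24]{Bla24} H.~Black. Nearly optimal bounds for sample-based testing and learning of $k$-monotone functions. In \emph{RANDOM}, 2024. arXiv:2310.12375.

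\bibitem[Bub15]{Bub15} S.~Bubeck. Convex optimization: algorithms and complexity. \emph{Foundations and Trends in Machine Learning}, 2015.

\bibitem[CDLNS23a]{CDLNS23a} X.~Chen, A.~De, Y.~Li, S.~Nadimpalli, and R.~Servedio. Mildly exponential lower bounds on tolerant testers for monotonicity, unateness, and juntas. arXiv:2309.12513, 2023.

\bibitem[CDLNS23b]{CDLNS23b} X.~Chen, A.~De, Y.~Li, S.~Nadimpalli, and R.~Servedio. Testing intersecting and union-closed families. arXiv:2311.11119, 2023.

\bibitem[CGGKW17]{CGGKW17} C.~Canonne, E.~Grigorescu, S.~Guo, A.~Kumar, and K.~Wimmer. Testing $k$-monotonicity. In \emph{ITCS}, 2017. arXiv:1609.00265.

\bibitem[CWX17]{CWX17} X.~Chen, E.~Waingarten, and J.~Xie. Beyond Talagrand functions: new lower bounds for testing monotonicity and unateness. In \emph{STOC}, 2017.

\bibitem[Fer24]{Fer24} R.~Ferreira Pinto Jr. Directed isoperimetry and monotonicity testing: a dynamical approach. In \emph{FOCS}, 2024.

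\bibitem[FF25]{FF25} Y.~Fei and R.~Ferreira Pinto Jr. On the spectral expansion of monotone subsets of the hypercube. arXiv:2505.02685, 2025.

\bibitem[GKW19]{GKW19} E.~Grigorescu, A.~Kumar, and K.~Wimmer. Flipping out with many flips: hardness of testing $k$-monotonicity. \emph{SIAM Journal on Discrete Mathematics}, 2019. arXiv:1705.04205.

\bibitem[Hoe63]{Hoe63} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{Journal of the American Statistical Association}, 1963.

\bibitem[KMS18]{KMS18} S.~Khot, D.~Minzer, and M.~Safra. On monotonicity testing and Boolean isoperimetric-type theorems. \emph{SIAM Journal on Computing}, 2018.

\bibitem[LRS13]{LRS13} Y.~T.~Lee, S.~Rao, and N.~Srivastava. A new approach to computing maximum flows using electrical flows. In \emph{STOC}, 2013.

\bibitem[LRV22]{LRV22} J.~Lange, R.~Rubinfeld, and A.~Vasilyan. Properly learning monotone functions via local correction. In \emph{FOCS}, 2022.

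\bibitem[LV23]{LV23} J.~Lange and A.~Vasilyan. Agnostic proper learning of monotone functions: beyond the black-box correction barrier. In \emph{FOCS}, 2023. arXiv:2304.02700.

\bibitem[Mar58]{Mar58} A.~A.~Markov. On the inversion complexity of a system of functions. \emph{Journal of the ACM}, 1958.

\bibitem[Nes04]{Nes04} Y.~Nesterov. \emph{Introductory Lectures on Convex Optimization}. Kluwer, 2004.

\bibitem[PR07]{PR07} M.~Parnas and D.~Ron. Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. \emph{Theoretical Computer Science}, 2007.

\bibitem[PRW22]{PRW22} R.~Pallavoor, S.~Raskhodnikova, and E.~Waingarten. Approximating the distance to monotonicity of Boolean functions. \emph{Random Structures \& Algorithms}, 2022.

\bibitem[Tal96]{Tal96} M.~Talagrand. How much are increasing sets positively correlated? \emph{Combinatorica}, 1996.

\end{thebibliography}

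\end{document}
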